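\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}

\title{Identity Testing of Noncommutative Rational Circuits\\ in Randomized Quasipolynomial Time}
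\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hrube\v{s} and Wigderson \cite{HW15} reduced identity testing and the elimination of divisions in noncommutative computation to one question: how large must matrices be before a nonzero rational expression is defined and nonzero on them? For formulas, Derksen and Makam \cite{DM17} proved a linear bound. For \emph{circuits} with inverse gates, the known bound is exponential.

We prove that, in characteristic zero, every nonzero rational circuit of size $s$ is defined and invertible on matrices of dimension $s^{O(\log s)}$, however deeply its inverses are nested. This gives a randomized quasipolynomial-time black-box identity test for rational circuits, and eliminates divisions from circuits at quasipolynomial cost. For rational formulas, it lowers the dimension from $O(s)$ to $(\log s)^{O(\log\log s)}$. The proof builds on the method of Arvind, Chatterjee and Mukhopadhyay \cite{ACM22}, who expand a rational formula around a point of a division algebra. We use a division algebra whose elements are scalar matrices to leading order, so that the two halves of a computation can be handled on the same vector space.
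\end{abstract}

\section{Introduction}\label{sec:intro}

Noncommutative algebraic complexity is concerned with computation over variables that do not commute. When inverse gates are allowed, the objects computed are the elements of the \emph{free skew field}. Following Amitsur \cite{Ami66}, they can be described by matrix evaluation. An expression is \emph{defined} at a tuple of square matrices if each of its inverse gates receives an invertible matrix. Two expressions, each defined somewhere, are the same element if they agree wherever both are defined. Unlike in the commutative case, inverses cannot be moved to the top of an expression, and the number of nested inverses, the \emph{inversion height}, is an essential parameter.

The \emph{rational identity testing} problem (RIT) asks whether an expression is nonzero in the free skew field. Hrube\v{s} and Wigderson \cite{HW15} showed that its randomized complexity is governed by the least dimension of a tuple at which a nonzero expression is defined and nonzero. The same dimension governs the cost of removing divisions from a computation of a polynomial. They left open the problem of bounding it.

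For \emph{formulas} the picture is by now quite complete. A formula of size $s$ is an entry of the inverse of a linear pencil of size $O(s)$ \cite{HW15}, and Derksen and Makam \cite{DM17} deduced that dimension $O(s)$ suffices. Deterministic polynomial-time white-box algorithms are given in \cite{GGOW16,IQS18}. Arvind, Chatterjee and Mukhopadhyay constructed quasipolynomial-size hitting sets, first for inversion height two \cite{ACM22} and then for all formulas \cite{ACM24}. Polynomial-size hitting sets over $\Q$ were announced recently \cite{OAI26}.

Much less is known for \emph{circuits}, which may reuse intermediate results. They are exponentially stronger: a generic matrix can be inverted by a circuit of polynomial size, but only by formulas of exponential size \cite{HW15}. A circuit of size $s$ can have inversion height $\Omega(s)$ and need a pencil of size $2^{\Omega(s)}$, so the results above give only dimension and running time $2^{O(s)}$. The best upper bound for RIT of circuits that we know of is a recent polynomial-space white-box algorithm (see the account in \cite{Lu26}, where it is cited as [AJ26]). The published efficient tests for circuits exclude inverses, and also restrict the degree \cite{BW05}, the sparsity \cite{AJMR19}, or the shape of the circuit \cite{AJMR19,BR24}.

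Is there a subexponential bound on the dimension, and with it a subexponential-time identity test, for general rational circuits? Our main result answers both questions.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $\F$ be a field of characteristic zero, and let $\Phi$ be a nonzero rational circuit over $\F$ of depth at most $\delta$, where $\delta\ge2$. For every $D\ge \delta^{c\log\delta}$ there is a tuple of $D\times D$ matrices over $\F$ at which $\Phi$ is defined and invertible. In particular, dimension $s^{O(\log s)}$ suffices for circuits of size $s$.
\end{theorem}

\begin{corollary}\label{cor:rit}
Given a rational circuit over $\Q$ described by $s$ bits, we can decide whether it is nonzero in randomized time $s^{O(\log s)}$, with one-sided error. The algorithm uses the circuit only through one evaluation on matrices over a prime field.
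\end{corollary}

\begin{corollary}\label{cor:div}
In characteristic zero, a noncommutative polynomial of degree $q\ge1$ that has a rational circuit of size $s$ has a division-free circuit of size $s^{O(\log s)}q^2$.
\end{corollary}

Even for formulas, the theorem improves almost exponentially on the dimension given by \cite{DM17}.

\begin{corollary}\label{cor:formula}
In characteristic zero, a nonzero rational formula of size $s$ is defined and invertible at some tuple of dimension $(\log s)^{O(\log\log s)}$.
\end{corollary}

Some circuits of size $s$ need dimension $\Omega(s^{1/3})$ (Section~\ref{sec:conclusion}). We do not obtain a polynomial upper bound, and that question stays open.

\subsection*{Proof Idea}

We start from the method of \cite{ACM22}. To get past a layer of inverse gates, find a tuple $X$ \emph{inside a division algebra} at which the inputs of those gates are nonzero, and hence invertible. Then substitute $X+x$ for the variables. The rest of the computation becomes a series of generalized words $a_0x_{i_1}a_1\cdots x_{i_q}a_q$, in the sense of Vol\v{c}i\v{c} \cite{Vol18}, with coefficients $a_j$ from the division algebra. To evaluate these words one passes to a tensor product, so the dimensions needed by successive layers multiply. In \cite{ACM24} this leads to dimension $s^{O(h)}$ for formulas of size $s$ and inversion height $h$, which is too much when $h$ is as large as $s$.

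We choose the division algebra so that the tensor product becomes unnecessary. In characteristic two, consider
\[
\hat\alpha=\begin{pmatrix}\alpha&0\\ t&\alpha\end{pmatrix},\qquad
\hat\beta=\begin{pmatrix}\beta&t\\ 0&\beta\end{pmatrix}.
\]
Their commutator is $t^2I$, and they generate a division algebra in which \emph{every} nonzero element has the form $t^j(\gamma I+O(t))$ for a nonzero scalar $\gamma$. Yet this algebra contains generic $2\times2$ matrices. The same is possible in every dimension that is a power of the characteristic (Section~\ref{sec:embed}), and characteristic zero is handled by reduction modulo a prime.

Now cut the circuit at half of its inversion height, and take a generic tuple $X$ in such an algebra, of a dimension that suffices for the lower half. To leading order in $t$, the coefficients $a_j$ act as scalars. So the matrices needed by the upper half can act on the \emph{same} space as $X$, and we pay the maximum of the two dimensions instead of their product. This reuse of occupied space is reminiscent of catalytic computation \cite{BCKLS14,CM24}.

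There are three obstacles. First, leading terms may cancel, as in $ax-xa$. We therefore use a direct sum of $m$ independent copies of $X$, which we call \emph{colours}. Section~\ref{sec:colours} shows that $m$ can be polynomial in the height and in the \emph{logarithm} of the pencil size. Second, the upper half need not be defined at $X$, so it has no power series there. We work instead with a sequence of pencils, called a \emph{ladder}, and take the leading term of each pencil. Third, with $m$ colours the gates of the upper half are $m\times m$ matrices, and inverting these could multiply the height by $m$. We avoid this by placing the colours on the diagonal of a cyclic division algebra, using the substitution from \cite{ACM24}.

If $D(h)$ is the dimension needed for height $h$, the outcome is $D(2h)\le m\,D(h)$. At height one, the same step lets us square the degree that we can handle, again at the cost of a factor $m$. For a circuit of depth $\delta$ there are $O(\log\delta)$ steps in all, and $m=\delta^{O(1)}$.

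\subsection*{Organization}
Section~\ref{sec:prelim} recalls pencils and cyclic division algebras, and turns circuits into ladders. Section~\ref{sec:embed} constructs the nearly scalar division algebra and explains how to take the leading term of a pencil. Section~\ref{sec:colours} bounds the number of colours. Section~\ref{sec:together} carries out the recursion and proves the results above. Section~\ref{sec:conclusion} discusses what remains.

\section{Background and Notation}\label{sec:prelim}

Logarithms are to base two, $[M]=\{1,\dots,M\}$, and $k$ is always an infinite field. Tensor products of algebras are over $k$ unless marked otherwise. We write $\M_N(\cdot)$ for $N\times N$ matrices. A \emph{tuple of dimension $N$} consists of one $N\times N$ matrix for each of the variables $x_1,\dots,x_n$, with entries in any extension of the ground field.

\subsection{Algebraic Complexity}

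A \emph{rational circuit} has leaves labelled by variables or constants, sum and product gates of fan-in two, and inverse gates. Every gate has a path to the output. The size is the number of gates, so a circuit of depth $\delta$ has size less than $2^{\delta+1}$. The inversion height of a gate is the largest number of inverse gates on a path ending at it, the gate itself included. A circuit is \emph{nonzero} if it is defined and nonzero at some tuple. Equivalently, in the free skew field it never inverts zero and has a nonzero output \cite{Ami66,HW15}.

Let $E$ be a division algebra of finite dimension $e$ over $k$. We regard it as a subalgebra of $\M_e(k)$, acting on itself by left multiplication. A \emph{pencil} of size $S$ over $E$ is $L=A_0+\sum_{i=1}^nA_ix_i$ with $A_i\in\M_S(E)$. At a tuple $X$ of dimension $N$ we put
\[
L(X)=A_0\otimes I_N+\sum_iA_i\otimes X_i .
\]
The pencil is \emph{full} if $L(X)$ is invertible for some $X$. In that case $\det L(X)$ is a nonzero polynomial over $k$ in the entries of $X$, in dimension $N$ and in all its multiples. Hence $X$ can be taken over $k$, and finitely many full pencils are invertible at a common tuple. We use this without further comment.

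Let $L^-$ be $L$ without its last row and column; the empty matrix counts as invertible. If $L^-(X)$ is invertible, the \emph{value} $\val_L(X)$ is the Schur complement of $L^-(X)$ in $L(X)$. Thus $\det L(X)=\det L^-(X)\det\val_L(X)$. With $\epsilon$ the last unit vector, put
\[
L^+=\begin{pmatrix}L&\epsilon\\ \epsilon^T&0\end{pmatrix}.
\]
Then $L^+(X)$ is invertible exactly when $L^-(X)$ is, and the last diagonal block of its inverse is $-\val_L(X)$.

We need two standard theorems.

\begin{theorem}[\cite{FR04}; see also \cite{IQS18}]\label{thm:shrunk}
If a pencil $A_0+\sum_iA_ix_i$ of size $S$ over the field $k$ is not full, there is a subspace $U\subseteq k^S$ with $\dim\sum_{i=0}^nA_iU<\dim U$.
\end{theorem}

\begin{theorem}[Sch\"utzenberger; see \cite{Eil74}]\label{thm:sch}
Let $B_1,\dots,B_n\in\M_w(k)$, let $\bc$ be a row vector and $\bb$ a column vector, and write $B_\omega=B_{i_1}\cdots B_{i_q}$ for a word $\omega=i_1\cdots i_q$. If $\bc B_\omega\bb\ne0$ for some word, then this holds for a word of length less than $w$.
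\end{theorem}

\subsection{Cyclic Division Algebra}\label{sec:cyclic}

Let $K=k(y)$, where $y$ is a nonempty finite list of commuting variables. Take disjoint copies $y^1,y^2,\dots$ of this list, and put $K_M=k(y^1,\dots,y^M)$ and $\Omega=\bigcup_MK_M$. Let $\sigma$ be the automorphism of $K_M$ that shifts the $M$ copies cyclically. For a new variable $z$, let $k_M=K_M^\sigma(z)$. The cyclic algebra
\[
\C_M=\bigoplus_{j=0}^{M-1}K_M(z)\,\xi^j,\qquad \xi^M=z,\qquad \xi f=\sigma(f)\xi,
\]
has dimension $M^2$ over $k_M$. It embeds in $\M_M(K_M(z))$: the element $f$ goes to $\diag(f,\sigma f,\dots,\sigma^{M-1}f)$, and $\xi$ goes to the cyclic shift with weights $1,\dots,1,z$. Any $k_M$-basis $C_1,\dots,C_{M^2}$ of $\C_M$ is a $K_M(z)$-basis of $\M_M(K_M(z))$ \cite[\S14]{Lam01}.

\begin{fact}\label{fact:div}
For every $E$ as above, $E\otimes K$ and $E\otimes\C_M$ are division algebras.
\end{fact}

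\begin{proof}
The ring $E\otimes K_M$ is a central localization of a polynomial ring over $E$, so it is a domain. The ring $E\otimes\C_M$ is a central localization of the skew polynomial ring $(E\otimes K_M)[\xi;\sigma]$, so it is a domain too. A domain of finite dimension over a field is a division algebra.
\end{proof}

The next lemma is a case of the regularity lemma of \cite{IQS18}.

\begin{lemma}\label{lem:round}
If $L^-(X)$ is invertible and $\val_L(X)\ne0$ for some tuple $X$ of dimension $N$, then $L$ is invertible at some tuple of dimension $N$.
\end{lemma}

\begin{proof}
The hypothesis is a nonempty Zariski-open condition defined over $k$. Since $\C_N$ spans the matrix algebra and $k_N$ is infinite, the condition holds for a tuple $X$ from $\C_N$. Then $\val_L(X)$ is a nonzero element of $E\otimes\C_N$, hence invertible.
\end{proof}

\subsection{Ladders}

\begin{definition}
A \emph{ladder} of height $h$ over $E$ is a sequence of pencils $\bL=(L_1,\dots,L_h)$ such that, for every $j$ and every tuple $X$,
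\[
L_1(X),\dots,L_{j-1}(X)\text{ invertible}\quad\Longrightarrow\quad L_j^-(X)\text{ invertible}.
\]
A \emph{witness} is a tuple at which all the $L_j$ are invertible. The ladder is \emph{full} if it has a witness. Its \emph{weight} is $(n+1)(S+1)e$, where $S$ is the largest size of the pencils.
\end{definition}

If $(L)$ is a ladder of height one, then $\det L^-(X)$ has no zeros, so it is constant in each dimension. Hence $\val_L(X)$ is a polynomial in the entries of $X$. The \emph{order} of the ladder is the least $q$ such that the homogeneous part of degree $q$ of $\val_L$ is nonzero in some dimension.

\begin{lemma}\label{lem:circuit}
Let $\Phi$ be a nonzero rational circuit over $k$ of size $s$ and depth $\delta$. There is a full ladder over $k$, of height at most $\delta+1$ and with pencils of size at most $s2^\delta$, such that $\Phi$ is defined and invertible at each of its witnesses.
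\end{lemma}

\begin{proof}
As in \cite{HW15}, we give each gate a pencil $L$ such that, wherever the gate is defined, $L^-$ is invertible and $\val_L$ is the value of the gate. A leaf is its own $1\times1$ pencil. Given $L=\left(\begin{smallmatrix}A&b\\a&c\end{smallmatrix}\right)$ with $A=L^-$, and similarly $L'$, we use
\[
\begin{pmatrix}A&0&b\\0&A'&b'\\a&a'&c+c'\end{pmatrix},\qquad
\begin{pmatrix}A&0&b&0\\0&A'&0&b'\\0&a'&-1&c'\\a&0&c&0\end{pmatrix},\qquad
\begin{pmatrix}L&\epsilon\\-\epsilon^T&0\end{pmatrix}
\]
for the sum, the product and the inverse. All gates get pencils of size at most $2^\delta$.

Let $h-1$ be the inversion height of $\Phi$. For $j<h$, let $L_j$ be the pencil of the product of the inputs of all inverse gates of inversion height $j$. Let $L_h$ be the pencil of the output. By induction on $j$, the pencils $L_1,\dots,L_{j-1}$ are invertible at $X$ exactly when all gates of inversion height less than $j$ are defined at $X$. In that case $L_j^-(X)$ is invertible, so we have a ladder. At a tuple where $\Phi$ is defined and nonzero, $L_1,\dots,L_{h-1}$ are invertible and $\val_{L_h}\neq0$. By Lemma~\ref{lem:round}, $L_h$ is full as well.
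\end{proof}

\section{Embedding Generic Matrices inside a Nearly Scalar Division Algebra}\label{sec:embed}

Let $k$ have characteristic $p>0$, and let $d=p^r$ with $r\ge1$. We use the classical matrix model of the Weyl algebra in characteristic $p$ \cite{Rev73}. On the $d$-dimensional space $k[u_1,\dots,u_r]/(u_1^p,\dots,u_r^p)$, let $\Gamma_l$ be multiplication by $u_l$ and let $\partial_l=\partial/\partial u_l$. Then $\Gamma_l^p=\partial_l^p=0$ and $[\partial_l,\Gamma_l]=1$, and all other pairs commute. The monomials $\Gamma^I\partial^J$, for $I,J\in\{0,\dots,p-1\}^r$, form a basis of $\M_d(k)$.

Let the list $y$ consist of variables $\alpha_l,\beta_l$ for $l\in[r]$, and $c_{iIJ}$ for $i\in[n]$ and $I,J$ as above. Let $K=k(y)$, and let $K_0$ be the subfield generated over $k$ by all $\alpha_l^p$, $\beta_l^p$ and $c_{iIJ}$. In $\M_d(K[[t]])$ define
\begin{equation}\label{eq:A}
\hat\alpha_l=\alpha_lI+t\Gamma_l,\quad \hat\beta_l=\beta_lI+t\partial_l,\quad
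\A=\sum_{I,J}K_0[[t]]\,\hat\alpha^I\hat\beta^J,\quad
X_i=\sum_{I,J}c_{iIJ}\,\hat\alpha^I\hat\beta^J .
\end{equation}
For $f\in\A$, let $f^{(a)}\in\M_d(\Omega[[t]])$ be obtained by replacing $y$ with $y^a$.

\begin{theorem}\label{thm:scalar}
\begin{enumerate}
\item $\A$ is a ring. Reduction modulo $t$ maps it onto the scalar matrices $K\cdot I$, with kernel $t\A$.
\item For every $E$, the ring $R=E\otimes\A$ has $R/tR=E\otimes K$, and every element outside $tR$ is invertible. In particular $R[1/t]$ is a division algebra.
\item The entries of the tuples $X^{(1)},X^{(2)},\dots$ are algebraically independent over $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\hat\alpha_l^p=\alpha_l^pI$, $\hat\beta_l^p=\beta_l^pI$ and $[\hat\beta_l,\hat\alpha_l]=t^2I$, and all other pairs commute. So $\A$ is closed under multiplication. The monomials $\hat\alpha^I\hat\beta^J$ reduce to the scalars $\alpha^I\beta^J$, which form a basis of $K$ over $K_0$. This proves (1), and shows that $\A$ is free over $K_0[[t]]$. Hence $R$ is $t$-adically complete, and (2) follows from Fact~\ref{fact:div}.

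The monomial $\hat\alpha^I\hat\beta^J$ equals $t^{|I|+|J|}\Gamma^I\partial^J$ plus terms of lower degree in $\Gamma,\partial$. So these monomials form a basis of $\M_d(k(\alpha,\beta,t))$. The entries of $X$ therefore arise from the variables $c_{iIJ}$ by an invertible linear change over $k(\alpha,\beta,t)$. This gives (3).
\end{proof}

\subsection*{The leading term of a pencil}

Reducing a pencil modulo $t$ may make it singular. This is repaired by rescaling, as in Langton's semistable reduction \cite{Lan75} and in algorithms for the degree of a Dieudonn\'e determinant \cite{Hir19,Oki23}. We need a version that treats $L$ and $L^-$ together.

Let $R$ be any ring with a central non-zero-divisor $t$ such that $\bar R=R/tR$ is a division ring and all elements outside $tR$ are invertible. Let $B$ be an $R$-bimodule on which left and right multiplication by $t$ agree and are injective. A bar denotes reduction modulo $t$. We use three notions.
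\begin{itemize}
\item An $S\times S$ matrix $G$ over $\bar B$ is \emph{hollow} if $VGU=0$ for a left $\bar R$-space $V$ of row vectors and a right $\bar R$-space $U$ of column vectors with $\dim U+\dim V>S$.
\item An \emph{evaluation} $\rho$ maps $R$ and $B$ to $\M_N(\cO)$, for a discrete valuation ring $\cO$. It is a ring homomorphism on $R$, it is a bimodule map on $B$, and it sends $t$ to a uniformizer times $I_N$.
\item A \emph{rescaling} of a square matrix $H$ over $B$ is a matrix $H'=PHQ$ with entries in $B$, where
\[
P=\begin{pmatrix}P^-&0\\ *&t^{a}\end{pmatrix},\qquad Q=\begin{pmatrix}Q^-&*\\0&t^{b}\end{pmatrix}
\]
are invertible over $R[1/t]$ and $a,b\in\mathbb Z$.
\end{itemize}
For a rescaling we have $(H')^-=P^-H^-Q^-$. Under any evaluation, the Schur complement gets multiplied by $t^{a+b}$.

\begin{lemma}\label{lem:rescale}
Suppose that $\rho(H)$ and $\rho(H^-)$ have nonzero determinants for some evaluation $\rho$. Then $H$ has a rescaling $H'$ such that neither $G=\bar H'$ nor $G^-$ is hollow.
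\end{lemma}

\begin{proof}
Let $v$ be the valuation of $\cO$, and let $S$ be the size of $H$. Choose a rescaling for which the pair of nonnegative integers
\[
\bigl(v(\det\rho((H')^-)),\ v(\det\rho(H'))\bigr)
\]
is lexicographically least. Invertible matrices over $\bar R$ lift to invertible matrices over $R$, and rescaling by such lifts does not change the pair.

Suppose $G^-$ is hollow. After a change of bases it has an $r\times c$ zero block with $r+c>S-1$. Multiply the $S-r$ rows of $H'$ outside this block by $t$, and divide the $c$ columns of the block by $t$. The entries stay in $B$, and the first coordinate changes by $N(S-1-r-c)<0$. This is a contradiction.

Suppose next that $G$ is hollow, with spaces $U$ and $V$. Let $U^-$ and $V^-$ consist of their vectors with last coordinate zero. As $G^-$ is not hollow, $\dim U^-+\dim V^-\le S-1$. Hence $\dim U+\dim V=S+1$, and each of $U,V$ contains a vector with last coordinate $1$. Use these two vectors as the last column of $\bar Q$ and the last row of $\bar P$, and include bases of $U^-$ and $V^-$ among the other columns and rows. After this change of bases, $G$ has an $r\times c$ zero block with $r+c=S+1$ that meets the last row and the last column. Multiply the $c-1$ rows outside the block by $t$, and divide its $c$ columns by $t$. Inside $(H')^-$, exactly $c-1$ rows and $c-1$ columns are affected, so the first coordinate is unchanged. The second drops by $N$, again a contradiction.
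\end{proof}

The ladder condition survives reduction for the following reason.

\begin{fact}\label{fact:gauss}
Let $f,g$ be multivariate polynomials over a discrete valuation ring, with $\bar f\ne0$. If every zero of $f$ over the algebraic closure of the fraction field is a zero of $g$, then $\bar f$ divides a power of $\bar g$.
\end{fact}

\begin{proof}
By the Nullstellensatz, $g^l=ff_1$ for some $l$ and some polynomial $f_1$ over the fraction field. By Gauss's lemma $f_1$ has integral coefficients.
\end{proof}

As a first application, we pass from characteristic zero to characteristic $p$.

\begin{lemma}\label{lem:modp}
Let $\bL$ be a full ladder over a field $\F$ of characteristic zero, and let $p$ be a prime. There is a full ladder $\mathbf G$ of the same height and weight, over an infinite field of characteristic $p$, such that $\bL$ has a witness in every dimension in which $\mathbf G$ has one.
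\end{lemma}

\begin{proof}
Being a ladder and having a witness of a given dimension do not depend on the field containing the coefficients. So we may assume that $\F$ is a finite extension of $\Q(z_1,\dots,z_l)$ with $l\ge1$. The Gauss extension of the $p$-adic valuation extends to a discrete valuation of $\F$. Its ring $R$ has an infinite residue field of characteristic $p$.

Let $B=R\oplus\bigoplus_iRx_i$, and multiply each $L_j$ by a constant so that its entries lie in $B$. An integer witness provides an evaluation, so Lemma~\ref{lem:rescale} gives rescalings $H_j$ of the $L_j$. By Theorem~\ref{thm:shrunk}, the reductions $G_j=\bar H_j$ and $G_j^-$ are full. If $\det G_j$ is a nonzero polynomial in some dimension, so is $\det L_j$.

It remains to check that $\mathbf G=(G_1,\dots,G_h)$ is a ladder. Suppose $G_1,\dots,G_{j-1}$ are invertible at $Z$. Replacing $Z$ by a direct sum of copies, we may assume that $\det G_j^-$ is a nonzero polynomial in the dimension of $Z$. Fact~\ref{fact:gauss}, with $f=\det H_j^-$ and $g=\prod_{l<j}\det H_l$, shows that $G_j^-(Z)$ is invertible.
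\end{proof}

\section{Few Colours for Generalized Pencils over a Division Algebra}\label{sec:colours}

In this section $k$ has any characteristic, and $K$, $K_M$, $\Omega$ are as in Section~\ref{sec:cyclic}.

\begin{definition}
A \emph{generalized pencil} $G$ of size $S$ is an $S\times S$ matrix whose entries are sums of terms $\varepsilon f$ and $\varepsilon fx_ig$, with $\varepsilon\in E$ and $f,g\in K$. Here $x_i$ commutes with $E$ but not with $K$. Formally, the entries lie in the $(E\otimes K)$-bimodule
\[
\bar B=(E\otimes K)\oplus\bigoplus_{i=1}^n(E\otimes K\otimes K).
\]
We write $G_0(y)$ for the constant part and $G_i(y,y')$ for the coefficient of $x_i$, where $y$ is the argument of the left factor $f$ and $y'$ that of the right factor $g$.
\end{definition}

A \emph{coloured point} $(\chi,Z)$ is a tuple $Z$ over an extension of $\Omega$, together with a map $\chi$ that gives each matrix index a positive integer, its \emph{colour}. The matrix $G(\chi,Z)$ has $(a,b)$ block
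\[
[a=b]\,G_0(y^{\chi(a)})+\sum_iZ_i[a,b]\,G_i(y^{\chi(a)},y^{\chi(b)}).
\]
We define $G^-$, $G^+$ and $\val_G$ as for pencils. We call $G$ \emph{$M$-colourable} if it is invertible at a point with at most $M$ colours, and \emph{colourable} if this holds for some $M$.

Such a point can be taken with $Z$ over $k$, and then its colours can be renamed freely. Let $\chi_{M,N}$ be the \emph{balanced} colouring, which uses each colour in $[M]$ exactly $N$ times. The direct sum of the $M$ cyclic renamings of a point with colours in $[M]$ is balanced. So $G$ is $M$-colourable if and only if $\det G(\chi_{M,N},Z)$ is a nonzero polynomial in $Z$ for some $N$, and then this holds for all multiples of $N$.

Balanced points are described by an ordinary pencil over a division algebra. Map $K=K_1$ into $\C_M$, so that $f$ becomes $\diag(f(y^1),\dots,f(y^M))$. As in \cite{ACM24}, substitute $\sum_lC_lx_{il}$ for $x_i$. This turns $G$ into a pencil $G^{[M]}$ of size $S$ over $E\otimes\C_M$, with ground field $k_M$ and $nM^2$ variables. Over a field containing $K_M(z)$, the algebra $\C_M$ becomes the full matrix algebra. Under this identification,
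\begin{equation}\label{eq:dictionary}
G^{[M]}(Y)=G(\chi_{M,N},Z),\qquad\text{where } Z_i=\sum_lC_l\otimes Y_{il},
\end{equation}
for tuples $Y$ of dimension $N$, and $Y\mapsto Z$ is a linear bijection. In particular, $G$ is $M$-colourable if and only if $G^{[M]}$ is full.

\begin{lemma}\label{lem:hollow}
A generalized pencil that is not colourable is hollow.
\end{lemma}

\begin{proof}
Fix $M$. Call a family $(U_a,U'_a)_{a\in[M]}$ of $\Omega$-subspaces of $E^S\otimes\Omega$ \emph{admissible} if
\[
G_0(y^a)U_a\subseteq U'_a\quad\text{and}\quad G_i(y^a,y^b)U_b\subseteq U'_a\qquad\text{for all }a,b\in[M],\ i\in[n].
\]
Its \emph{deficiency} is $\sum_a(\dim U_a-\dim U'_a)$.

Consider the pencil over $\Omega$ with $(a,b)$ block $[a=b]\,G_0(y^a)x_{0a}+\sum_iG_i(y^a,y^b)x_{iab}$. If it were full, it would be invertible at a tuple with all $x_{0a}$ invertible. Multiplying block row $a$ by $x_{0a}^{-1}$ would show that $G$ is $M$-colourable. So Theorem~\ref{thm:shrunk} gives a subspace $U$ for this pencil. The projections of $U$ to the $M$ blocks, together with their images, form an admissible family of positive deficiency.

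Admissible families are closed under sum and intersection, and the deficiency is modular. So among the families of maximum deficiency there is a least one, $(U_a^M,U_a'^M)_a$. Being canonical, it is preserved by right multiplication by nonzero elements of $E$. For the same reason, $U^M_{\pi(a)}=\pi U_a^M$ and $U'^M_{\pi(a)}=\pi U_a'^M$ for every permutation $\pi$ of finitely many colours with $\pi[M]=[M]$, where $\pi$ acts on $\Omega$ by $y^a\mapsto y^{\pi(a)}$. Hence every pair contributes the same amount $\delta_M\ge1$ to the deficiency.

Dropping the last pair from the family for $M+1$ leaves an admissible family for $M$. So $\delta_{M+1}\le\delta_M$, and in case of equality $U_1^M\subseteq U_1^{M+1}$ and $U_1'^M\subseteq U_1'^{M+1}$. It follows that $U_1^M$ and $U_1'^M$ are independent of $M$ for large $M$. These limit spaces are invariant under every $\pi$ that fixes the colour $1$. The entries of their reduced echelon bases are then fixed by all such $\pi$, so they lie in $k(y^1)$.

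Thus there are right $(E\otimes K)$-subspaces $U,U'$ of $(E\otimes K)^S$, with $\dim U>\dim U'$, such that $U_a^M$ and $U_a'^M$ are spanned by $U(y^a)$ and $U'(y^a)$. Let $V$ be the space of rows annihilating $U'$. Admissibility gives $V(y^1)G_0(y^1)U(y^1)=0$ and $V(y^1)G_i(y^1,y^2)U(y^2)=0$. Since $K\otimes K$ embeds in $K_2$, this says $VGU=0$. Finally $\dim U+\dim V>S$.
\end{proof}

We now bound the number of colours. The next lemma says that two groups of colours can be almost entirely identified. Its proof is the leading-monomial argument that Forbes, Shpilka, Tzameret and Wigderson \cite{FSTW21} use for multiples of $\prod_i(x_i+y_i)$.

\begin{lemma}\label{lem:merge}
Let $\Psi=\sum_{l=1}^wf_l(y^1,\dots,y^M)\,g_l(\tilde y^1,\dots,\tilde y^M)\ne0$, where $f_l,g_l$ are rational functions over $k$ and the $\tilde y^a$ are further copies of $y$. There is a set $I\subseteq[M]$ with $M-|I|\le\log w$ such that $\Psi$ stays nonzero when we put $\tilde y^a=y^a$ for all $a\in I$.
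\end{lemma}

\begin{proof}
After clearing denominators, the $f_l$ and $g_l$ are polynomials. Take a maximal $I$ for which the result $\Psi_I$ of the substitution is nonzero, and let $r=M-|I|$. View $\Psi_I$ as a polynomial in the remaining $r$ pairs of lists, over the field $k(y^a:a\in I)$. The matrix whose $(\mu,\nu)$ entry is the coefficient of $y^\mu\tilde y^\nu$ has rank at most $w$.

Give $y^\mu\tilde y^\nu$ the multidegree $\mu+\nu$. Let $\Psi_0$ be the component of $\Psi_I$ of lexicographically largest multidegree. The rows and columns of its monomials form a triangular submatrix with nonzero diagonal. So $\Psi_0$ has at most $w$ monomials.

By maximality of $I$, the polynomial $\Psi_I$ vanishes if we put $\tilde y^a=y^a$ for any one $a\notin I$. This substitution respects the multidegree, so $\Psi_0$ vanishes as well. Set all $\tilde y$ variables to $1$ in $\Psi_0$. This keeps the monomials distinct, and gives a nonzero polynomial that vanishes whenever one of its $r$ lists is set to all ones. Such a polynomial has at least $2^r$ monomials. Indeed, expand it in the monomials of the last list. The coefficients sum to zero, so at least two are nonzero, and each has the same property for the other $r-1$ lists. Hence $2^r\le w$.
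\end{proof}

Call $G$ \emph{narrow} if the block matrix $(G_i(y^a,y^b))_{a,b\in[M]}$ has rank at most $Se$ over $\Omega$, for all $i\in[n]$ and all $M$. The main result of this section is proved by doubling the length of products while preserving their span, in the spirit of \cite{FS13}.

\begin{theorem}\label{thm:colours}
Let $G$ be a narrow and colourable generalized pencil, and let $W\ge(n+1)(S+1)e$. If $G^-$ is $M$-colourable, then $G$ is $(M+\lceil2\log W\rceil^2)$-colourable.
\end{theorem}

\begin{proof}
We treat all coefficients as matrices over fields, through $E\subseteq\M_e(k)$. Write $G_i=\sum_{\mu,\nu}f_\mu(y)\Lambda_{\mu\nu}g_\nu(y')$, where the $\Lambda_{\mu\nu}$ are matrices over $k$ and each of the families $(f_\mu)$, $(g_\nu)$ is linearly independent over $k$. With enough colours, the matrices $(f_\mu(y^a))_{a,\mu}$ and $(g_\nu(y^b))_{b,\nu}$ have full column rank. So narrowness implies that the block matrix $(\Lambda_{\mu\nu})$ has rank at most $Se$. Hence $G_i(y,y')=P_i(y)Q_i(y')$, with inner dimension at most $Se$.

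Pad the $P_i$ with zero rows to the size of $G^+$, place them side by side, and append the last $e$ columns of the identity matrix. Call the result $P$. Form $Q$ from the $Q_i$ in the transposed way. Then
\[
G_i^+(y,y')=P(y)\,\Pi_i\,Q(y')
\]
for coordinate projections $\Pi_i\in\M_w(k)$, where $w\le W$. For a coloured point $\mathbf p=(\chi,Z)$ at which $G^-$ is invertible, define
\[
T(\mathbf p)_{ab}=Q(y^{\chi(a)})\,\bigl[G^+(\mathbf p)^{-1}\bigr]_{ab}\,P(y^{\chi(b)}).
\]
The bottom right $e\times e$ corner of this $w\times w$ matrix is the $(a,b)$ block of $-\val_G(\mathbf p)$. Let $\cS_J\subseteq\M_w(k)$ be the least subspace such that $T(\mathbf p)_{ab}\in\cS_J\otimes\Omega$ for all $a,b$ and all such points that have $Z$ over $k$ and at most $J$ colours. Put $\ell=\lceil2\log W\rceil$.

\begin{claim}\label{claim:double}
$\cS_J\,\Pi_i\,\cS_J\subseteq\cS_{J+\ell}$ for all $J$ and $i$.
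\end{claim}

\begin{proof}
Let $\varphi$ be a linear functional that does not vanish on $\cS_J\Pi_i\cS_J$. Then there are points $\mathbf p,\mathbf p'$ with $Z$ over $k$, on disjoint sets of $J$ colours each, and indices $a,b,a',b'$ such that
\[
\varphi\bigl(T(\mathbf p)_{ab}\,\Pi_i\,T(\mathbf p')_{a'b'}\bigr)\neq0 .
\]
This expression has the form in Lemma~\ref{lem:merge}, with at most $w^2$ terms. So we can rename all but at most $\ell$ of the colours of $\mathbf p'$ to colours of $\mathbf p$ and keep it nonzero. Let $\mathbf p''$ be the direct sum of the two points, with one extra entry $1$ in $Z_i$ at position $(b,a')$. Then $G^+(\mathbf p'')$ is block triangular and invertible, and
\[
T(\mathbf p'')_{ab'}=-T(\mathbf p)_{ab}\,\Pi_i\,T(\mathbf p')_{a'b'} .
\]
As $\mathbf p''$ has at most $J+\ell$ colours, $\varphi$ does not vanish on $\cS_{J+\ell}$.
\end{proof}

Let $\cP_q$ be the span of all products $T_1\Pi_{i_1}T_2\cdots\Pi_{i_{l-1}}T_l$ with $1\le l\le q$ and $T_1,\dots,T_l\in\cS_M$. Since $\cP_{q+1}=\cP_1+\sum_i\cP_q\Pi_i\cP_1$, this chain stops growing by $q=w^2\le 2^\ell$. Call its limit $\cP$. Also $\cP_{2q}\subseteq\cP_q+\sum_i\cP_q\Pi_i\cP_q$. So $\ell$ applications of Claim~\ref{claim:double} give $\cP\subseteq\cS_{M'}$, where $M'=M+\ell^2$.

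Choose $q$ and $N$ such that $\det G(\chi,Z)$ is a nonzero polynomial for $\chi=\chi_{qM,N}$, and such that $G^-$ is invertible at a point $(\chi_{M,N},Z^*)$ with $Z^*$ over $k$. Let $Z^0$ be the direct sum of $q$ copies of $Z^*$, on disjoint sets of colours. All blocks of $T^0=T(\chi,Z^0)$ lie in $\cS_M\otimes\Omega$. For a generic tuple $Z$ and a new variable $\theta$, the geometric series gives
\[
T(\chi,Z^0+\theta Z)=\sum_{l\ge0}(-\theta)^l\,T^0\Bigl(\bigl(\textstyle\sum_i\Pi_i\otimes Z_i\bigr)T^0\Bigr)^l .
\]
Every block of every term is a linear combination of elements of $\cP$. If the bottom right corner vanished on $\cP$, then $\val_G(\chi,Z^0+\theta Z)$ would vanish identically, and so would $\det G(\chi,Z)$. So the corner does not vanish on $\cS_{M'}$.

Thus there is a point with at most $M'$ colours at which $G^-$ is invertible and $\val_G\ne0$. The direct sum of its cyclic renamings is a balanced point with the same properties. By \eqref{eq:dictionary} and Lemma~\ref{lem:round}, the pencil $G^{[M']}$ is full.
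\end{proof}

\section{Putting the Pieces Together}\label{sec:together}

The following proposition is the recursive step. Its first part asks only that $d$ \emph{divide} $N$, and the resulting dimension is $mN$ rather than $mdN$.

\begin{proposition}\label{prop:step}
Let $k$ have characteristic $p>0$, and let $d>1$ be a power of $p$. Let $\bL=(L_1,\dots,L_h)$ be a full ladder over $E$ of weight $W$. Let $0\le g<h$, and suppose that $L_1,\dots,L_g$ are invertible at some tuple of dimension $d$. For every $m\ge1+h\lceil2\log W\rceil^2$ there is a full ladder $\bL'$ of height $h-g$ and weight at most $Wm^4$, whose ground field extends $k$, with the following properties.
\begin{enumerate}
\item If $\bL'$ has a witness of dimension $N$ and $d$ divides $N$, then $\bL$ has a witness of dimension $mN$.
\item Suppose $h=1$. Suppose that the coefficient of $\theta^q$ in $\val_{L_1}(Y+\theta Z)$ is nonzero, for some direct sum $Y$ of tuples of dimension $d$ and some tuple $Z$. Then $\bL'$ has order at most $q$.
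\end{enumerate}
\end{proposition}

\begin{proof}
Take $K$, $\A$ and $X$ from \eqref{eq:A}. Put
\[
R=E\otimes\A,\qquad B=R\oplus\bigoplus_{i=1}^nE\otimes(\A\otimes_{k[t]}\A),
\]
and write elements of the $i$-th summand as sums of generalized words $\varepsilon fx_if'$. The module $\A$ is torsion-free, hence flat, over $k[t]$. So $B$ has no $t$-torsion. By Theorem~\ref{thm:scalar}, we are in the setting of Lemma~\ref{lem:rescale}, and $B/tB$ is the bimodule $\bar B$ of Section~\ref{sec:colours}.

For integers $M,N$ with $d\mid N$, and a tuple $Z$ of dimension $MN$, put
\[
\rho(f)=\bigoplus_{a=1}^Mf^{(a)}\otimes I_{N/d},\qquad
\rho(\varepsilon f)=\varepsilon\otimes\rho(f),\qquad
\rho(\varepsilon fx_if')=\varepsilon\otimes\rho(f)Z_i\rho(f').
\]
We call $(M,N)$ the \emph{type} of $\rho$. Modulo $t$, each $f^{(a)}$ is a scalar matrix. So for every matrix $H$ over $B$ and every $Z$, whether or not it commutes with $\rho(\A)$,
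\begin{equation}\label{eq:key}
\rho(H)\equiv\bar H(\chi_{M,N},Z)\pmod t .
\end{equation}
Unless $Z$ is specified, we take its entries to be indeterminates.

\paragraph{The shift.}
Fix a large integer $\kappa$, and let $H_j=L_j(X+t^\kappa x)$. This is a matrix over $B$, and $\rho(H_j)=L_j(\rho(X)+t^\kappa Z)$.

Let $j\le g$. By Theorem~\ref{thm:scalar}(3), $L_j(X)$ is invertible over $K((t))$. We take $\kappa$ larger than the order of the poles of its inverse. Then, for every type, $\det\rho(H_j)$ is a nonzero constant times a polynomial $F_j\in\Omega[[t]][Z]$ with $\bar F_j=1$.

Let $j>g$. If $N$ is a multiple of $d$ and of the dimension of a witness, then $\det\rho(H_j)$ and $\det\rho(H_j^-)$ are nonzero polynomials for the type $(1,N)$. A suitable $Z$ over $k$ therefore gives an evaluation as in Lemma~\ref{lem:rescale}. Let $H'_j$ be the rescaling it provides, and let $G^j=\bar H'_j$. By Lemma~\ref{lem:hollow}, both $G^j$ and $(G^j)^-$ are colourable. Put $F_j=\det\rho(H_j')$. This is again a nonzero constant multiple of $\det\rho(H_j)$, and $\bar F_j=\det G^j(\chi_{M,N},Z)$ by \eqref{eq:key}. We define
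\[
\bL'=\bigl((G^{g+1})^{[m]},\dots,(G^h)^{[m]}\bigr).
\]
Its weight is at most $(nm^2+1)(S+1)em^2\le Wm^4$.

\paragraph{$\bL'$ is a ladder.}
By \eqref{eq:dictionary}, it suffices to prove the following for all $j>g$ and all $M,N$.
\begin{quote}
$(*)$ If $G^{g+1},\dots,G^{j-1}$ are invertible at $(\chi_{M,N},Z^1)$, then so is $(G^j)^-$.
\end{quote}
The hypothesis also holds for some tuple $Z^*$ over $k$ in place of $Z^1$. Add to the given point several copies of $Z^*$ on new colours, and then take several copies of the whole. In this way we obtain a point that satisfies the hypothesis, has the given point as a direct summand, and has a type $(M',N')$ with $d\mid N'$ for which $\det(G^j)^-$ is a nonzero polynomial.

For this type, let $F=\det\rho((H_j')^-)$. It is a nonzero constant multiple of $\det L_j^-(\rho(X)+t^\kappa Z)$. As $\bL$ is a ladder, every zero of $F$ is a zero of $F_1\cdots F_{j-1}$. By Fact~\ref{fact:gauss}, $\bar F$ divides a power of $\bar F_{g+1}\cdots\bar F_{j-1}$. So $(G^j)^-$ is invertible at the enlarged point, and hence at the given one.

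\paragraph{$\bL'$ is full.}
We first check that $G^j$ is narrow. Let $L_j=A_0+\sum_iA_ix_i$ have size $S_j$, and let $H_j'=PH_jQ$. For the type $(M,d)$, let $Z_i$ be the $M\times M$ array of identity blocks $I_d$, and let the other matrices of $Z$ be zero. The evaluations of $H'_j$ at $Z$ and at $0$ differ by $t^\kappa\rho(P)(A_i\otimes Z_i)\rho(Q)$, which has rank at most $S_jed$. By \eqref{eq:key}, this difference reduces to $(G^j_i(y^a,y^b))_{a,b}\otimes I_d$. Reduction does not increase rank, so $G^j$ is narrow.

If $G^{g+1},\dots,G^{j-1}$ are all $M$-colourable, they are invertible at a common balanced point with $M$ colours. By $(*)$, $(G^j)^-$ is $M$-colourable. By Theorem~\ref{thm:colours}, $G^j$ is $(M+\lceil2\log W\rceil^2)$-colourable. Starting with $M=1$ at $j=g+1$, we find that all $G^j$ are $m$-colourable. So $\bL'$ is full.

\paragraph{Proof of part (1).}
By \eqref{eq:dictionary}, for the type $(m,N)$ we have $\bar F_j\neq0$ for all $j>g$. This holds for $j\le g$ too. So every $\det L_j$ is a nonzero polynomial in dimension $mN$.

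\paragraph{Proof of part (2).}
Write $\val_{L_1}(\rho(X)+\theta Z)=\sum_l\theta^lv_l(Z)$. Since $\val_{L_1}$ is a polynomial, $v_l$ has entries in $\Omega[t][Z]$ that are homogeneous of degree $l$ in $Z$. Let $q_0$ be the least $l$ for which $v_l\ne0$ for some type. The hypothesis and Theorem~\ref{thm:scalar}(3), with $N=d$, show that $q_0\le q$. Fix a type with $v_{q_0}\ne0$, and let $t^{c_0}$ be the largest power of $t$ dividing $v_{q_0}$ for that type. The number $c_0$ does not depend on $\kappa$, so we may require $\kappa>c_0$.

There is an integer $\lambda$, the same for all types, such that the Schur complement in $\rho(H_1')$ equals
\[
t^{-\lambda}\sum_{l\ge q_0}t^{\kappa l}v_l(Z).
\]
The determinant of $\rho((H_1')^-)$ is constant in $Z$, and it is a unit by $(*)$. So this Schur complement has coefficients in $\Omega[[t]]$, and it reduces to $\val_{G^1}(\chi_{M,N},Z)$. For the fixed type, integrality of the part of degree $q_0$ gives $\lambda\le\kappa q_0+c_0<\kappa(q_0+1)$. Hence, for every type, all terms with $l>q_0$ vanish modulo $t$, and $\val_{G^1}$ is homogeneous of degree $q_0$. It is nonzero for some type $(m,N)$, because $G^1$ is $m$-colourable. By \eqref{eq:dictionary}, $\bL'$ has order at most $q_0$.
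\end{proof}

We now fix the parameters. Let $p$ be a prime, and let $\tau\ge\max(p,\tau_0)$ be an integer, where $\tau_0$ is a large absolute constant. Let $m$ be a power of $p$ with $\tau^4\le m<\tau^5$, and put $W^*=2^{2\tau}$. Then $m\ge1+2\tau(4\tau)^2$. So Proposition~\ref{prop:step} applies with this $m$ to all ladders of height at most $2\tau$ and weight at most $W^*$. The next two statements concern all division algebras over all infinite fields of characteristic $p$.

\subsection*{Witnesses for ladders of height one}

\begin{lemma}\label{lem:heightone}
Let $\mu\ge0$. A full ladder $(L)$ of order at most $2^{2^\mu}$ and weight $W\le W^*/m^{4\mu}$ has a witness of dimension $m^{\mu+1}$. Moreover, the order of a full ladder of height one is always less than its weight.
\end{lemma}

\begin{proof}
View $L^+=A_0^++\sum_iA_i^+x_i$ as a pencil over $k$ of size $w=(S+1)e$. It is invertible at every tuple. Put $B_i=-(A_0^+)^{-1}A_i^+$ and $T(Y)=(I-\sum_iB_i\otimes Y_i)^{-1}$. Each of the $e^2$ coordinates of $\val_L$ has the form
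\[
\bc\,T\,\bb=\sum_\omega(\bc B_\omega\bb)\,x_\omega
\]
for vectors $\bc,\bb$ over $k$. A nonzero homogeneous noncommutative polynomial of degree $q$ is nonzero at a tuple of any dimension above $q$: take the transition matrices of a path spelling one of its words. So the order is the least length of a word $\omega$ with $\bc B_\omega\bb\ne0$ in some coordinate. By Theorem~\ref{thm:sch}, it is less than $w\le W$.

We use induction on $\mu$. For $\mu=0$, the order is at most two, so $\val_L$ is nonzero in dimension $m\ge3$. Now apply Lemma~\ref{lem:round}.

Let $\mu\ge1$, $q=2^{2^{\mu-1}}$ and $d=m^\mu$. Take a word $\omega$ of length at most $q^2$ with $\bc B_\omega\bb\ne0$. Write it as $\omega_0i_1\omega_1\cdots i_r\omega_r$, where the $i_l$ are letters, $r\le q$, and each $\omega_l$ has length at most $q$. In the nonzero product
\[
\bc\,B_{\omega_0}B_{i_1}B_{\omega_1}\cdots B_{i_r}B_{\omega_r}\,\bb
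\]
we replace $B_{\omega_0},\dots,B_{\omega_r}$ one at a time. When the turn of $\omega_l$ comes, the product reads $\bc'B_{\omega_l}\bb'\neq0$, with $\bc',\bb'$ over $k$. The pencil
\[
\begin{pmatrix}I-\sum_iB_ix_i&\bb'\\-\bc'&0\end{pmatrix}
\]
has value $\bc'T\bb'$. It is a ladder of height one over $k$, of order at most $q$ and weight at most $2W$, and it is full by Lemma~\ref{lem:round}. By induction it has a witness $Y^l$ over $k$ of dimension $d$. So $\bc'\,T(Y^l)_{a_lb_l}\,\bb'\ne0$ for some $a_l,b_l\in[d]$. We replace $B_{\omega_l}$ by the block $T(Y^l)_{a_lb_l}\in\M_w(k)$.

Let $Y=Y^0\oplus\dots\oplus Y^r$. For each $l\in[r]$, put a $1$ in the matrix $Z_{i_l}$, in row $b_{l-1}$ of summand $l-1$ and column $a_l$ of summand $l$. Let all other entries of $Z$ be zero. The entry of $\bc\,T(Y+\theta Z)\,\bb$ in row $a_0$ of the first summand and column $b_r$ of the last is
\[
\theta^r\,\bc\,T(Y^0)_{a_0b_0}B_{i_1}T(Y^1)_{a_1b_1}\cdots B_{i_r}T(Y^r)_{a_rb_r}\,\bb\ \ne\ 0 .
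\]
So Proposition~\ref{prop:step}, with $g=0$, gives a full ladder $\bL'$ of height one, order at most $q$ and weight at most $Wm^4$. By induction $\bL'$ has a witness of dimension $d$. Hence $(L)$ has a witness of dimension $md$.
\end{proof}

\subsection*{Witnesses for ladders of any height}

\begin{theorem}\label{thm:ladder}
Every full ladder of height at most $\tau$ and weight at most $2^\tau$ has a witness of dimension $m^{2\lceil\log\tau\rceil+2}=\tau^{O(\log\tau)}$.
\end{theorem}

\begin{proof}
Let $\mu=\lceil\log\tau\rceil+1$, so that $W^*\le2^{2^\mu}$. We prove the following by induction on $\nu$, for $0\le\nu\le\lceil\log\tau\rceil$: a full ladder of height $h\le2^\nu$ and weight at most $W^*/m^{4(\mu+\nu)}$ has a witness of dimension $m^{\mu+\nu+1}$.

The case $\nu=0$ is Lemma~\ref{lem:heightone}. Let $\nu\ge1$, $g=2^{\nu-1}$ and $d=m^{\mu+\nu}$. If $h\le g$, take a direct sum of $m$ witnesses of dimension $d$. Otherwise, $(L_1,\dots,L_g)$ has a witness of dimension $d$ by induction. The ladder $\bL'$ of Proposition~\ref{prop:step} has height at most $g$ and weight at most $W^*/m^{4(\mu+\nu-1)}$. So it too has a witness of dimension $d$, and the given ladder has a witness of dimension $md$.

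Finally, take $\nu=\lceil\log\tau\rceil$. Since $\log m^{4(\mu+\nu)}=O(\log^2\tau)$ is at most $\tau$ for $\tau\ge\tau_0$, the weight bound $2^\tau$ is within the allowed range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ladder of Lemma~\ref{lem:circuit} has height at most $\delta+1$ and weight $2^{O(\delta)}$. Apply Lemma~\ref{lem:modp} and Theorem~\ref{thm:ladder} with $\tau=O(\delta)$, once for $p=2$ and once for $p=3$. We get witnesses of dimensions $D_2$ and $D_3$, a power of two and a power of three, both at most $\delta^{O(\log\delta)}$. Every $D\ge D_2D_3$ is a nonnegative integer combination of $D_2$ and $D_3$. A direct sum of witnesses is a witness, and witnesses can be taken over $\F$.
\end{proof}

\subsection*{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:rit}]
Let $D=s^{O(\log s)}$ be as in Theorem~\ref{thm:main}, and let $c'$ be a large constant. Choose an integer tuple $X$ of dimension $D$ with random $c's$-bit entries, and a random $c's$-bit prime $\pi$. Evaluate $\Phi$ at $X$ modulo $\pi$, and accept if the result is defined and nonzero. This takes time $s^{O(\log s)}$. If we accept, then $\Phi(X)$ is defined and nonzero over $\Q$.

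Conversely, let $\Phi$ be nonzero. Let $L_j$ be the pencils of Lemma~\ref{lem:circuit}, and let $b$ be the product of the denominators of the constants of $\Phi$. Then $F=b\prod_j\det(bL_j)$ is a nonzero integer polynomial in the entries of $X$, of degree $2^{O(s)}$. By the Schwartz--Zippel lemma, $F(X)\ne0$ with high probability. The integer $F(X)$ has $c'2^{O(s)}$ bits, so with high probability $\pi$ does not divide it. In that case all $L_j(X)$ are invertible modulo $\pi$. The construction of the $L_j$ is valid over any field, so $\Phi(X)$ is defined and invertible modulo $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:div}]
This is the argument of \cite{HW15}, with our bound on the dimension. Let $\Phi$ compute the polynomial $f\ne0$, and let it be defined at a tuple $X$ of dimension $D=s^{O(\log s)}$. Substitute $X_i+\theta(x_iI-X_i)$ for $x_i$, with $\theta$ a central variable. Each gate becomes a power series in $\theta$ whose coefficients are $D\times D$ matrices of polynomials. At an inverse gate the constant term is an invertible matrix over $\F$. So the coefficients up to $\theta^q$ can be computed without divisions, with $O(q^2D^3)$ operations per gate. The output series is $f(X+\theta(xI-X))$, because the two agree under every substitution of matrices for $x$. It has degree at most $q$ in $\theta$, and its coefficients sum to $f(x)I$.
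\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formula}]
A rational function with a formula of size $s$ has a formula of depth $O(\log s)$ \cite{HW15}. Take such a formula for the output and for the input of each inverse gate. All of them are nonzero. By Theorem~\ref{thm:main}, in one common dimension $(\log s)^{O(\log\log s)}$, each is defined and invertible on a nonempty Zariski-open set. Choose a tuple in the intersection of these sets. Equivalent formulas agree wherever both are defined. So, by induction from the leaves, the original formula is defined and invertible there.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that quasipolynomial dimension suffices for all rational circuits. Polynomial dimension is necessary. The $d\times d$ matrix with entries $x_1^jx_2^i$, for $0\le i,j<d$, is invertible over the free skew field, but by the Cayley--Hamilton theorem it is singular at every tuple of dimension less than $d$ \cite{DM17}. Gaussian elimination, with all pivots inverted, turns it into a nonzero circuit of size $O(d^3)$ that is undefined at all such tuples. Our proof loses a polynomial factor $m$ at each of $O(\log s)$ levels of recursion, and a polynomial upper bound would require sharing the colours between levels.

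Over an infinite field of characteristic $p$, Lemma~\ref{lem:circuit} and Theorem~\ref{thm:ladder} give dimension $(ps)^{O(\log ps)}$. We do not know how to remove the dependence on $p$. Finally, circuits with repeated squaring can carry out the Kronecker substitution, so a deterministic version of Corollary~\ref{cor:rit} would also derandomize identity testing for general commutative circuits.

\end{document}
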